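\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Wall-crossing surgery]{Wall-crossing surgery and the Betti numbers of symplectic 6-manifolds with vanishing canonical class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We build symplectic 6-manifolds by inserting necks that carry a Hamiltonian circle action with prescribed fixed surfaces. We show that every pair $(b_2,b_3)$ with $b_2\geq 1$ and $b_3$ even is realized by infinitely many homotopy types of closed simply connected symplectic 6-manifolds with $c_1=0$. For any finitely presented fundamental group the same holds once $b_2$ and $b_3$ are large, and so every even Euler characteristic occurs.
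\end{abstract}

\maketitle

\section{Introduction}

Baldridge and Kirk \cite{BK} used coisotropic Luttinger surgery on $T^6$ to find infinitely many homotopy types of closed symplectic 6-manifolds with $c_1=0$ and bounded Betti numbers. The members of their family have $b_1=3$ and $\chi=0$, and are distinguished by their first homology. Using a different surgery, we obtain infinite families in which the fundamental group and all the Betti numbers are fixed, and we determine exactly which Betti numbers occur in the simply connected case.

\begin{thm}\label{main1}
For all integers $b\geq 1$ and $g\geq 0$ there are infinitely many pairwise non-homotopy equivalent closed simply connected symplectic $6$-manifolds $X$ with
$$c_1(X)=0,\qquad b_2(X)=b,\qquad b_3(X)=2g.$$
One of them has torsion-free homology.
\end{thm}

This range is optimal, because a closed symplectic 6-manifold has $b_2\geq1$ and $b_3$ even. The case $b=1$, $g=0$ gives a symplectic manifold with $c_1=0$ and the integral homology groups of $\CP^3$.

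\begin{thm}\label{main2}
For every finitely presented group $G$ there is a constant $c(G)$ such that, for all integers $b,g\geq c(G)$, there are infinitely many pairwise non-homotopy equivalent closed symplectic $6$-manifolds $X$ with
$$c_1(X)=0,\qquad \pi_1(X)\cong G,\qquad b_2(X)=b,\qquad b_3(X)=2g.$$
In particular, for every $G$, every even integer is the Euler characteristic of such a family.
\end{thm}

Throughout, $c_1$ is the integral class. None of our manifolds is a symplectic product $M^4\times F^2$. Indeed, such a product with $c_1=0$ has $F=T^2$ and $c_1(M)=0$. It is therefore not simply connected, and it has $b_2\leq 31$ by \cite{Bau,Li}, whereas we take $c(G)>31$. The manifolds of Theorem \ref{main2} carry no K\"ahler structure when $b_1(G)$ is odd. Those of Theorem \ref{main1} with $g=0$ carry no K\"ahler structure with $c_1=0$, since that would force $h^{3,0}=1$.

\medskip

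The surgery inserts a neck that lies over a symplectic 4-manifold $B$. The symplectic class of $B$ moves along a piecewise linear path, and at each corner of the path a circle collapses over a surface in $B$. The Betti numbers can be read off from the path. For Theorem \ref{main1}, $B$ is a K3 surface and the neck joins two copies of the complement of a quartic in $\CP^3$. For Theorem \ref{main2}, $B$ is a plumbing of six spheres and the neck is inserted near a Lagrangian Seifert manifold.

\medskip

Symplectic manifolds with $c_1=0$ are called symplectic Calabi--Yau manifolds. The question of how varied they are in dimension 6 goes back to Smith, Thomas and Yau \cite{STY}. Fine and Panov \cite{FP1} found the first simply connected non-K\"ahler example, using Reznikov's twistor spaces \cite{Rez}. Further examples are due to Akhmedov \cite{Akh} and to Torres and Yazinski \cite{TY}. The strongest earlier result that we know is in \cite{FP2}. There Fine and Panov realize every finitely presented group with $b_2$ and $b_3$ exceeding any given bound, and they find simply connected examples with $b_3=0$ and $b_2$ arbitrarily large. Their theorems do not prescribe the Betti numbers or the Euler characteristic, and do not give infinite families with bounded Betti numbers. Their construction supplies the starting manifold for Theorem \ref{main2}.

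Several ideas used here come from elsewhere. Wall crossing for circle actions is described by Guillemin and Sternberg \cite{GS}, and McDuff \cite{McD} built a closed 6-manifold by crossing walls along tori. Kotschick \cite{Kot} and Tolman \cite{Tol} used the periods of K3 surfaces to construct circle actions, and isolated fixed points of the kind in Section \ref{group} appear in \cite{Tol}. In complex geometry, gluing blown-up Fano threefolds along a K3 surface goes back to Kawamata and Namikawa \cite{KN}. Hashimoto and Sano \cite{HS} twisted this gluing to obtain non-K\"ahler complex threefolds with trivial canonical bundle and unbounded $b_2$; see also \cite{Lee}. Our extra freedom is that the complex structure of the K3 surface changes along the neck. The surfaces can then span its entire second homology.

\section{Wall-crossing surgery}

Let $S^1=\RR/\ZZ$, and write $\xi$ for the generator of a circle action. We identify circle bundles with Hermitian line bundles. A connection form satisfies $\alpha(\xi)=1$, so that $d\alpha$ represents $c(P):=-c_1(P)$. We do not distinguish a surface class from its Poincar\'e dual.

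Let $q:P\to B$ be a circle bundle over a 4-manifold. Suppose that $\omega_t$ are closed 2-forms on $B$ and $\alpha_t$ are connections with $\dot\omega_t=d\alpha_t$. On the product of $P$ with an interval, the form
\begin{equation}\label{free}
q^*\omega_t+dt\wedge\alpha_t
\end{equation}
is closed and invariant, with moment map $t$. It is symplectic exactly when every $\omega_t$ is.

Now let $B$ be compact and connected, possibly with boundary, and let $t_0<t_1<\dots<t_{r+1}$. We call $t_1,\dots,t_r$ the \emph{walls}. Suppose we are given the following.
\begin{enumerate}
\item[(N1)] Closed connected oriented surfaces $C_1,\dots,C_r$ in the interior of $B$.
\item[(N2)] Circle bundles $P_0,\dots,P_r$, identified over a collar of $\partial B$, and transverse sections $s_i$ of $P_i\otimes P_{i-1}^{-1}$ with oriented zero set $C_i$ and equal to $1$ on the collar. Thus $c(P_i)=c(P_{i-1})-[C_i]$.
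\item[(N3)] A continuous family of symplectic forms $\omega_t$, $t_0\leq t\leq t_{r+1}$, with $\omega_{t_i}$ positive on $C_i$. On $[t_i,t_{i+1}]$ the family is smooth and $\dot\omega_t=d\alpha_t$ for a smooth family of connections on $P_i$. Over the collar, $\alpha_t$ is independent of $t$.
\end{enumerate}

\begin{lem}\label{neck}
There is a compact symplectic $6$-manifold $Y$ with a circle action, a moment map $t:Y\to[t_0,t_{r+1}]$ and an invariant map $q:Y\to B$, with the following properties. Over the collar, and outside small intervals around the walls, $Y$ is given by \eqref{free}. For some small $\eta,\delta>0$, the part $Y_i=\{|t-t_i|\leq\eta\}$ is described by
\begin{equation}\label{conic}
uv=\delta s_i,\qquad t-t_i=|u|^2-|v|^2,\qquad (u,v)\in P_i\oplus P_{i-1}^{-1},
\end{equation}
where the circle acts on $(u,v)$ with weights $(1,-1)$.
\end{lem}

\begin{proof}
Consider one wall. Translate it to $t_i=0$, and write $s=s_i$, $C=C_i$. Let $\alpha^+$ and $\alpha^-$ be the connections at $t=0$ on $P_i$ and $P_{i-1}$. Then $\alpha^+$ and $-\alpha^-$ are the angular forms of $u$ and $v$. On the total space of $P_i\oplus P_{i-1}^{-1}$ put
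$$\Omega=q^*\omega_0+d\big(|u|^2\alpha^+-|v|^2\alpha^-\big).$$
This form is smooth, closed and invariant, with moment map $|u|^2-|v|^2$.

Choose an almost complex structure on $B$ that is tamed by $\omega_0$, preserves $TC$ and its symplectic complement, and makes $\nabla s$ complex linear along $C$. Lift it to the total space using the connections. If $\eta$ is small, $\Omega$ tames the lift on $\{|u|^2+|v|^2\leq3\eta\}$. This compact set contains $Y_i$ once $\delta\max|s|\leq\eta$.

The section $h=uv-\delta s$ has derivative $v\nabla u+u\nabla v-\delta\nabla s$. Its antilinear part has norm at most $K\delta|s|$ for a constant $K$, since the antilinear part of $\nabla s$ vanishes on $C$. On $Y_i$ its linear part has norm at least
$$(|u|^2+|v|^2)^{1/2}\geq(2\delta|s|)^{1/2},$$
and is nonzero where $s=0$. So $Y_i$ is smooth for small $\delta$, and its tangent spaces lie within $O(\delta^{1/2})$ of complex subspaces. Hence $\Omega$ is symplectic on $Y_i$.

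For $t>0$ we have $u\neq0$, and $(u/|u|,t)$ identifies this part of $Y_i$ with $P_i\times(0,\eta]$. There
$$\Omega=q^*\omega_0+d(t\alpha^++\gamma_t),\qquad
\gamma_t=|v|^2(\alpha^+-\alpha^-)=\frac{\delta^2}{2\pi|u|^2}\operatorname{Im}(\bar s\,\nabla s).$$
The $\gamma_t$ are smooth 1-forms on $B$ that vanish on the collar. For $\eta/2\leq t\leq\eta$ they tend to zero in $C^\infty$ as $\delta\to0$. The form \eqref{free} has the same expression with $\gamma_t$ replaced by $\gamma'_t=\int_0^t(\alpha_\tau-\alpha^+)\,d\tau$. Interpolate from $\gamma_t$ to $\gamma_t'$ on $[\eta/2,\eta]$ by a cutoff function of $t$. The result is again of type \eqref{free}. Its forms on $B$ are convex combinations of two forms close to $\omega_0$, so they are symplectic if first $\eta$ and then $\delta$ are small. The side $t<0$ is treated in the same way using $v$.
\end{proof}

We call $Y$ a \emph{neck}. Its topology is as follows.

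\begin{prop}\label{topology}
Suppose that $r\geq1$, that $B$ is simply connected and that $c_1(B,\omega_{t_0})=0$. Let $\FF$ be a field.
\begin{enumerate}
\item[(a)] $Y$ is simply connected, $\chi(Y)=\sum\chi(C_i)$ and $c_1(Y)=0$.
\item[(b)] For each $i$ there is a line bundle $N_i$ on $Y$ with a section that is nowhere zero on $\{t<t_i\}$ and over the collar. On $\{t>t_i\}$ this pair is the pullback of $(P_i\otimes P_{i-1}^{-1},s_i)$.
\item[(c)] Put $n_i=c_1(N_i)$. The map
$$H^2(B;\FF)\oplus\FF^r\to H^2(Y;\FF),\qquad(\lambda,x)\mapsto q^*\lambda+\textstyle\sum x_in_i,$$
is onto, with one-dimensional kernel. On each $Y_i$, every class in $H^2(Y;\FF)$ restricts to a class pulled back from $B$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{conic}, $t$ is a Morse--Bott function whose critical manifolds are the $C_i$, each of index 2. Up to homotopy, $Y$ is obtained from $P_0$ by successively attaching the disk bundles $\{u=0\}$ over the $C_i$. This gives the formula for $\chi$. The fiber generates $\pi_1(P_0)$ and is killed by the first attachment, so $\pi_1(Y)=1$.

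The rational equivariant first Chern class vanishes on the lowest level, where $TY\cong\CC\oplus q^*TB$. Suppose it vanishes on a sublevel set just below $t_i$. On a sublevel set just above $t_i$ it is then a multiple of the equivariant Thom class of the attached disk bundle. At a point of $C_i$ the Thom class restricts nontrivially, while the Chern class restricts to the sum of the weights $0,1,-1$. So the multiple is zero. By induction $c_1(Y)$ is torsion, and $H^2(Y;\ZZ)$ is torsion-free. This proves (a).

On $Y_i$ let $N_i=q^*P_{i-1}^{-1}$, with section $v$. This section trivializes $N_i$ for $t<t_i$. For $t>t_i$, multiplication by $u/\delta$ gives the identification in (b). We use these two identifications to extend $N_i$ over $Y$.

Relative to the levels below $t_i$, the class $n_i$ restricts to the Thom class of the $i$th disk bundle. Hence $n_1,\dots,n_r$ form a basis of $H^2(Y,P_0;\FF)$. By the Gysin sequence, $H^2(B;\FF)\to H^2(P_0;\FF)$ is onto and
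$$\dim H^2(P_0;\FF)-\dim H^1(P_0;\FF)=\dim H^2(B;\FF)-1.$$
The first assertion of (c) now follows from the exact sequence
$$0\to H^1(P_0;\FF)\to H^2(Y,P_0;\FF)\to H^2(Y;\FF)\to H^2(P_0;\FF)\to0.$$
The second holds because every $N_j|_{Y_i}$ is pulled back from $B$.
\end{proof}

\section{Producing simply connected 6-manifolds with $c_1=0$}

This section proves the following statement. Theorem \ref{main1} follows by letting $m$ run through $1$ and the primes.

\begin{thm}\label{sc}
For all integers $b\geq1$, $g\geq0$ and $m\geq1$ there is a closed simply connected symplectic $6$-manifold $X$ with $c_1(X)=0$, $b_2(X)=b$ and $b_3(X)=2g$, such that $H_2(X;\ZZ)$ has $p$-torsion exactly for the primes $p$ dividing $m$.
\end{thm}

Write the K3 lattice as
$$\Lambda=U\oplus\Lambda',\qquad\Lambda'=U_1\oplus U_2\oplus E_8\oplus E_8.$$
Here $E_8$ is negative definite, and $U,U_1,U_2$ are hyperbolic planes with standard isotropic bases $(e,f)$, $(e_1,f_1)$, $(e_2,f_2)$. A \emph{root} is a vector of square $-2$. Put $H=e_1+2f_1$ and $H'=e_2+2f_2$. These are orthogonal primitive vectors of square 4.

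A \emph{polygon} consists of vectors $v_0,\dots,v_r\in\Lambda$ and real numbers $c_0,\dots,c_r>0$ with
$$v_0=4H,\qquad v_r=-4H',\qquad\textstyle\sum c_iv_i=0.$$
Put $\ell=\sum c_i$. Let $\beta:[0,\ell]\to\Lambda\otimes\RR$ be the path that starts at $0$ and moves with velocity $v_i$ for time $c_i$, in order. It ends at $0$. For $1\leq i\leq r$, its velocity drops by $A_i=v_{i-1}-v_i$ at time $t_i=c_0+\dots+c_{i-1}$. The polygon is \emph{admissible} if
\begin{enumerate}
\item[(P1)] $\beta(t)^2>0$ for $0<t<\ell$;
\item[(P2)] each $A_i$ is primitive, and $A_i^2=2g_i-2$ with $g_i\geq0$;
\item[(P3)] $\beta(t_i)\cdot A_i>0$ and $(\beta(t_i)\cdot A_i)^2>\beta(t_i)^2A_i^2$.
\end{enumerate}

We first realize an admissible polygon by symplectic forms. Fix $t_0\in(0,t_1)$ and $t_{r+1}\in(t_r,\ell)$. Normalize the Fubini--Study form $\omega_{FS}$ so that it represents the hyperplane class.

\begin{lem}\label{K3}
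Given an admissible polygon, there are a K3 manifold $B$, an isometry $H^2(B;\ZZ)\cong\Lambda$, and a continuous family of symplectic forms $\omega_t$, $t_0\leq t\leq t_{r+1}$, smooth on each $[t_i,t_{i+1}]$, with $[\omega_t]=\beta(t)$ and the following properties.
\begin{enumerate}
\item[(a)] $A_i$ is represented by a connected $\omega_{t_i}$-symplectic surface of genus $g_i$.
\item[(b)] For $t$ near $t_0$, $(B,\omega_t)$ is a fixed smooth quartic in $\CP^3$ with the form $4t\,\omega_{FS}$. For $t$ near $t_{r+1}$ it is a fixed smooth quartic with the form $4(\ell-t)\,\omega_{FS}$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the Torelli theorem and the surjectivity of the period map in the following form \cite[VIII.12, VIII.14]{BHPV}. Let $\mathcal K$ be the space of pairs $(\Pi,\kappa)$, where $\Pi\subset\Lambda\otimes\RR$ is an oriented positive 2-plane, $\kappa\in\Pi^\perp$, $\kappa^2>0$, and no root is orthogonal to both. The period map identifies $\mathcal K$ with the moduli space of marked K3 surfaces equipped with a K\"ahler class. Moreover, marked K3 surfaces form a universal family, on whose base the period $\Pi$ is a local isomorphism. Consequently, a continuous path $(\Pi_t,\kappa_t)$ in $\mathcal K$ with $\Pi_t$ smooth is realized by a smooth family of complex structures $J_t$ on one marked manifold $B$, with $\kappa_t$ K\"ahler for $J_t$.

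Orient all positive 3-planes continuously. For $\beta^2>0$, let $\mathcal G(\beta)$ be the open set of those $\Pi$ for which $\RR\beta\oplus\Pi$ is a positive 3-plane with the chosen orientation. It is connected: it fibers, with open hemispheres as fibers, over the contractible space of positive 3-planes containing $\beta$. We will choose $\Pi_t\in\mathcal G(\beta(t))$ and let $\kappa_t$ be the projection of $\beta(t)$ to $\Pi_t^\perp$. Then $\kappa_t^2>0$.

Primitive vectors of square 4 in $\Lambda$ form a single orbit under isometries. So we can mark a smooth quartic so that its hyperplane class is $H$. Let $\Pi_{t_0}$ be its period. Composing the marking with $-1_U\oplus1_{\Lambda'}$ if necessary, we have $\Pi_{t_0}\in\mathcal G(H)$. Choose $\Pi_{t_{r+1}}$ in the same way using $H'$.

At a wall, (P3) says that $\beta(t_i)$ and $A_i$ span a plane of signature $(1,1)$. Its orthogonal complement contains a member of $\mathcal G(\beta(t_i))$. Move this member to general position inside $A_i^\perp$. We obtain $\Pi_{t_i}$ with $\Pi_{t_i}^\perp\cap\Lambda=\ZZ A_i$. Since $\kappa_{t_i}\cdot A_i=\beta(t_i)\cdot A_i>0$, the pair $(\Pi_{t_i},\kappa_{t_i})$ lies in $\mathcal K$.

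Keep $\Pi_t$ constant on closed neighborhoods of $t_0,\dots,t_{r+1}$, small enough that $(\Pi_t,\kappa_t)$ stays in $\mathcal K$. The sets $\mathcal G(\beta(t))$ form a bundle with connected fibers, so $\Pi_t$ extends to a smooth section. For each of the countably many roots, the planes orthogonal to it form a submanifold of codimension 2. A generic perturbation outside the chosen neighborhoods avoids all these submanifolds there. This gives a path in $\mathcal K$, and hence a family $J_t$, which we take to be constant near each $t_i$.

The class $\beta(t)-\kappa_t$ is the real part of the class of a holomorphic 2-form. Adding this real part to a K\"ahler form gives a form in the class $\beta(t)$ that tames $J_t$. Taming is an open and convex condition, so a partition of unity in $t$ produces a family $\omega_t$ of taming forms satisfying (b).

The Picard group of $J_{t_i}$ is $\ZZ A_i$, and $\kappa_{t_i}\cdot A_i>0$. By Riemann--Roch $A_i$ is effective, and every member of $|A_i|$ is reduced and irreducible. If $g_i=0$, the member is a smooth rational curve. If $g_i\geq1$, the system has no base points: this follows from $A_i^2=0$ and $h^0\geq2$ when $g_i=1$, and from \cite[Theorem 3.1]{SD} when $g_i>1$. A general member is then smooth. This proves (a).
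\end{proof}

\begin{prop}\label{closed}
An admissible polygon gives a closed simply connected symplectic $6$-manifold $X$ with $c_1(X)=0$ and
$$\chi(X)=-40+\sum_{i=1}^r(2-2g_i),\qquad\dim H^2(X;\FF)=r+1-\rho_\FF$$
for every field $\FF$. Here $\rho_\FF$ is the dimension of the span of $H,H',A_1,\dots,A_r$ in $\Lambda\otimes\FF$.
\end{prop}

\begin{proof}
Take $P_i$ with $c(P_i)=v_i$. On $[t_i,t_{i+1}]$ the forms $\dot\omega_t$ of Lemma \ref{K3} represent $v_i$, so they are the curvatures of a smooth family of connections, which we take to be constant near $t_0$ and $t_{r+1}$. Lemma \ref{neck} gives a neck $Y$. Near $t_0$ its form is $d(t\alpha)$, where $d\alpha=4\omega_{FS}$ on a quartic $D$.

The normal bundle of $D\subset\CP^3$ has Chern class $4H$. By the symplectic neighborhood theorem, a punctured neighborhood of $D$ in $(\CP^3,4a\,\omega_{FS})$ is $P_0\times(a',a)$ with the form $d(t\alpha)$, where the ratio $a'/a<1$ does not depend on $a$. Choose $a$ with $a'<t_0<a$. Let $W$ be the complement in $\CP^3$ of $D$ and of the region $t>t_0$. Then $W$ glues symplectically to the bottom of $Y$. Replacing $(t,\alpha)$ by $(\ell-t,-\alpha)$, we glue a similar piece $W'$ to the top. Put $X=W\cup Y\cup W'$. Since $\chi(W)=\chi(W')=4-24$, the formula for $\chi(X)$ follows.

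The variety $\CP^3\setminus D$ is affine, so $W$ is built from $\partial W$ by handles of index at least 3. Hence the pair $(X,Y)$ is 2-connected. It follows that $X$ is simply connected and that $H^2(X)\to H^2(Y)$ is injective with any coefficients. In particular $c_1(X)=0$.

By Mayer--Vietoris, the image of $H^2(X;\FF)$ consists of the classes whose boundary values extend over $W$ and $W'$. The group $H^2(W;\FF)$ is spanned by the hyperplane class, because $H^3(\CP^3,W;\FF)\cong H^1(D;\FF)=0$. The kernels of $q^*$ on $P_0$ and $P_r$ are spanned by $4H$ and $4H'$. Thus $q^*\lambda+\sum x_in_i$ extends over $X$ if and only if
$$\lambda\in\FF H\quad\text{and}\quad\lambda+\textstyle\sum x_iA_i\in\FF H'.$$
The space of such $(\lambda,x)$ is the space of linear relations among $H,H',A_1,\dots,A_r$, which has dimension $r+2-\rho_\FF$. Subtract the one-dimensional kernel from Proposition \ref{topology}(c).
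\end{proof}

It remains to find the polygons. Ours are close to the triangle with vertices $0$, $xH$, $bH'$, apart from an excursion in the isotropic direction $f$. That direction lets us prescribe each $A_i^2$ by solving a linear equation.

\begin{prop}\label{polygons}
For all $b\geq1$, $g\geq0$ and $m\geq1$ there is an admissible polygon with $r=21+b$ and $\sum g_i=g$ for which $H,H',A_1,\dots,A_r$ generate a subgroup of index $m$ in $\Lambda$.
\end{prop}

\begin{proof}
Put $x=40+g$. We choose $v_i=\mu_ie+w_i+\nu_if$ with $w_i\in\Lambda'$. Let $\mu_0,\dots,\mu_{20}$ be the periodic sequence $0,1,0,-1,0,\dots$, and let $\mu_i=0$ for $i>20$. Thus $\mu_{20}=0$ and $\sum\mu_i=0$. Set $\nu_0=0$ and
$$w_0=4H,\qquad w_{20}=-xH+bH',\qquad w_r=-4H'.$$

\smallskip
\emph{The vectors $w_j$ for $j>20$.} Choose $b+1$ roots $\rho_{21},\dots,\rho_r$ in the first $E_8$ with sum zero. This is possible because both pairs and triples of roots with sum zero exist. Prescribe
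$$w_{j-1}-w_j=\begin{cases}-xe_1+5e_2+\rho_{21}&j=21,\\ e_2+\rho_j&21<j<r,\\ -2xf_1+(2b+8)f_2+\rho_r&j=r.\end{cases}$$
These differences add up to $-xH+(b+4)H'=w_{20}-w_r$, as they must. Each is a root with positive product against $H'$. So for $j>20$, whatever the $\nu_j$, the class $A_j$ is a root with $H'\cdot A_j>0$.

\smallskip
\emph{The vectors $w_i$ for $0<i<20$.} Bars denote images in the free group $\Lambda'/\langle H,H'\rangle$ of rank 18. Let $\Xi$ be the subgroup obtained by replacing the second $E_8$ by a subgroup of index $m$. The elements $\bar w_{21},\dots,\bar w_{r-1}$ lie in $\Xi$. Their sum is nonzero, since its component in $U_1/\ZZ H$ is $bx\bar e_1$. Write the sum as $kz_2$, where $k\geq1$ and $z_2,\dots,z_{19}$ is a basis of $\Xi$. Put
$$\bar w_1=0,\qquad\bar w_2=-(z_2+\dots+z_{19}),\qquad\bar w_i=z_i\quad(3\leq i\leq19).$$
These elements generate $\Xi$, and
\begin{equation}\label{barrel}
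k\sum_{i=1}^{19}\bar w_i+\sum_{j=21}^{r-1}\bar w_j=0.
\end{equation}
By adding multiples of $H$, choose lifts $w_i$ with $12-8i<H\cdot w_i\leq16-8i$. Since $H\cdot w_0=16$ and $H\cdot w_{20}=-160-4g$, we get
\begin{equation}\label{degree}
H\cdot A_i>0\quad(1\leq i\leq19),\qquad H\cdot A_{20}>20+4g.
\end{equation}

\smallskip
\emph{The numbers $\nu_i$.} For $1\leq i\leq20$ we have $\mu_{i-1}-\mu_i=\pm1$, so $A_i$ is primitive. We require $A_i^2=-2$ for $i<20$, and $A_{20}^2=2g-2$. This amounts to
$$\nu_i-\nu_{i-1}=\tfrac12(\mu_{i-1}-\mu_i)\big((w_{i-1}-w_i)^2-A_i^2\big),$$
which determines integers $\nu_1,\dots,\nu_{20}$. Adding $nH'$ to $w_2$ preserves \eqref{barrel} and \eqref{degree}. It changes $\nu_{20}$ by $4n^2+O(n)$, because $\mu_1-\mu_2=\mu_2-\mu_3=1$. So we may assume $\nu_{20}>0$.

With all these choices fixed, let $M>\nu_{20}$ be a large prime. Put
$$\nu_{21}=-M-k\sum_{i=1}^{19}\nu_i,\qquad\nu_j=0\quad(j>21).$$
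Now (P2) holds, and $\sum g_i=g$.

\smallskip
\emph{Closing the polygon.} By the choice of $w_{20}$, and by \eqref{barrel},
\begin{align}
\tfrac x4v_0+v_{20}+\tfrac b4v_r&=\nu_{20}f,\label{rel1}\\
yv_0+k\sum_{i=1}^{19}v_i+\sum_{j=21}^{r-1}v_j+y'v_r&=-Mf,\label{rel2}
\end{align}
for some $y,y'\in\frac14\ZZ$ independent of $M$. Add $\epsilon=\nu_{20}/M$ times \eqref{rel2} to \eqref{rel1}. For large $M$ this is a relation $\sum c_iv_i=0$ with all $c_i>0$.

\smallskip
\emph{Admissibility.} On $(0,t_1]$ and on $[t_r,\ell)$, the path $\beta$ is a positive multiple of $H$ and of $H'$ respectively. The vectors $v_0,\dots,v_{20}$ do not depend on $M$. Hence $\beta=xH+O(\epsilon)$ on $[t_1,t_{20}]$, and
$$\beta(t_{20}+s)=(1-s)xH+sbH'+s\nu_{20}f+O(\epsilon),\qquad0\leq s\leq1=c_{20}.$$
For large $M$ this gives (P1) up to $t_{21}$. Together with \eqref{degree} and the inequality $(20+4g)^2>4(2g-2)$, it gives (P3) for $i\leq20$.

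On $[t_{21},t_r]$, compute $\beta$ backwards from $\beta(\ell)=0$. Its $e$-component is exactly zero, and its $\Lambda'$-component is $bH'+O(\epsilon)$. The $A_j$ with $j>20$ also have no $e$-component. So the $f$-components contribute neither to $\beta^2$ nor to $\beta\cdot A_j$. Conditions (P1) and (P3) follow on this interval too.

\smallskip
\emph{The index.} The subgroup in question is generated by $H$, $H'$ and the $v_i$. It contains $\nu_{20}f$ and $Mf$ by \eqref{rel1} and \eqref{rel2}, so it contains $f$. Modulo $f,H,H'$ it is $\ZZ e\oplus\Xi$, which has index $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sc}]
Apply Proposition \ref{closed} to this polygon. Since $\rho_\QQ=22$, we get $b_2(X)=b$ and $\chi(X)=2+2b-2g$. Hence $b_3(X)=2g$. The group $H_2(X;\ZZ)$ has $p$-torsion exactly when $\rho_{\FF_p}<22$, that is, when $p$ divides $m$.
\end{proof}

For $m=1$, all the homology of $X$ is torsion-free by Poincar\'e duality. This completes the proof of Theorem \ref{main1}.

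\section{Producing examples with a given fundamental group}\label{group}

Let $\Delta\subset PSL(2,\RR)$ be the orientation preserving subgroup of the reflection group of the regular right-angled pentagon. The orbifold $\mathcal O=\Delta\backslash\HH^2$ is a sphere with five cone points of order 2. Its unit tangent bundle
$$L=\Delta\backslash PSL(2,\RR)$$
is a Seifert manifold with Euler number $\pm\frac12$, and so a rational homology sphere. To distinguish homotopy types we use the finitely generated group
$$Q(X)=\operatorname{coker}\big(H^2(X;\ZZ)\otimes H^2(X;\ZZ)\xrightarrow{\ \cup\ }H^4(X;\ZZ)\big).$$

\begin{thm}\label{local}
Let $X$ be a closed connected symplectic $6$-manifold with $c_1(X)=0$. Suppose it contains a Lagrangian copy of $L$ for which $\pi_1(L)\to\pi_1(X)$ is trivial. Then there is a constant $c$ with the following property. For all integers $b,g\geq c$ and every prime $p$, a neighborhood of $L$ can be replaced so as to give a closed symplectic manifold $X'$ with
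$$c_1(X')=0,\qquad\pi_1(X')\cong\pi_1(X),\qquad b_2(X')=b,\qquad b_3(X')=2g,$$
and with $p$-torsion in $Q(X')$.
\end{thm}

Finitely many groups $Q(X')$ have torsion at only finitely many primes. So Theorem \ref{main2} follows from Theorem \ref{local} and the next lemma.

\begin{lem}\label{seed}
Every finitely presented group $G$ is the fundamental group of a manifold $X$ satisfying the hypotheses of Theorem \ref{local}.
\end{lem}

\begin{proof}
We use two results.

First, Panov and Petrunin \cite[Theorem 1.4]{PP} give a finite index subgroup $\Gamma$ of the reflection group of the right-angled dodecahedron for which the space $\HH^3/\Gamma$ has fundamental group $G$. The group they construct contains a central symmetry \cite[\S4]{PP}.

Second, let $M$ be a closed oriented hyperbolic 4-orbifold whose isotropy groups act by diagonal matrices with entries $\pm1$. Its twistor space is a symplectic orbifold. It is modelled on the adjoint orbit under $SO^+(4,1)$ of a complex structure $J\in\mathfrak{so}(4)$, with the Kirillov--Kostant form. Fine and Panov \cite[\S\S2--4]{FP2} resolve it by a modification in an arbitrarily small neighborhood of its singular set. The resolution $X$ is symplectic with $c_1(X)=0$, and the projection to the underlying space of $M$ induces an isomorphism on $\pi_1$.

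We construct a suitable $M$ by thickening and doubling, as in \cite{PP}, with one piece added. Let $\mathcal P$ be the right-angled 120-cell, with a facet $\Phi$ in $\HH^3\subset\HH^4$. The tiles of the associated tessellation that have a facet in $\HH^3$ form a convex set with right-angled corners. Extend the action of $\Gamma$ to $\HH^4$ so that it preserves orientation, and let $K_0$ be the quotient of this convex set. Normal geodesics exhibit $K_0$ as the mapping cylinder of $\HH^3/\Gamma^+\to\HH^3/\Gamma$, where $\Gamma^+$ is the subgroup preserving the orientation of $\HH^3$. By \cite{Arm}, $G$ is the quotient of $\Gamma$ by the subgroup generated by torsion. Since $\Gamma$ contains a central symmetry, $\Gamma^+$ maps onto $G$. Thus $\pi_1(\partial K_0)\to\pi_1(K_0)=G$ is onto.

Let $\mathcal P_4$ be the right-angled polytope made of the four tiles around a pentagon $\Phi_1\cap\Phi_2$ of $\mathcal P$. Any facet of $\mathcal P$ disjoint from $\Phi_1\cup\Phi_2$ is an entire facet of $\mathcal P_4$. Likewise, the facet of $\mathcal P$ opposite $\Phi$ is an entire facet of $K_0$. Glue $\mathcal P_4$ to $K_0$ along two such dodecahedra. The result $K$ is homeomorphic to $K_0$ and has right-angled corners. Its double $M$ is an orbifold of the required kind, and its underlying space has fundamental group $G$ by van Kampen's theorem.

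The pentagon is properly embedded in $K$ and meets $\partial K$ orthogonally. Its double is an embedded totally geodesic copy of $\mathcal O$. The corresponding group $\Delta$ lies in the subgroup $PSL(2,\RR)=SO^+(2,1)$ that acts trivially on the normal directions, and the isotropy groups of $M$ along $\mathcal O$ are those of $\Delta$.

Choose $J$, over a point of $\HH^2$, that exchanges the tangent and normal planes. Its $SO^+(2,1)$-orbit is free. The orbit is Lagrangian, because $J$ is orthogonal to $\mathfrak{so}(2,1)$ under the Killing form. It descends to a Lagrangian copy of $L$ in the smooth part of the twistor space, and hence in $X$. This copy projects to the 2-sphere underlying $\mathcal O$, so $\pi_1(L)\to\pi_1(X)$ is trivial.
\end{proof}

The rest of this section proves Theorem \ref{local}. We begin with the 4-manifold over which the neck will lie.

Choose a connection $\alpha$ on $L\to\mathcal O$ whose curvature $F=d\alpha$ vanishes near the cone points. Orient $\mathcal O$ so that $\int F=\frac12$, and regard $T^*\mathcal O$ as its holomorphic cotangent bundle, with tautological form $\theta$. It has five singular points of type $\CC^2/\pm1$. Let $B$ be the minimal resolution of a large disk bundle in $T^*\mathcal O$. The resolution is crepant, so $\omega_B=\operatorname{Re}d\theta$ is symplectic on $B$, and $c_1(B,\omega_B)=0$.

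The manifold $B$ retracts onto the proper transform $S$ of the zero section together with the exceptional curves $E_1,\dots,E_5$. These are spheres of square $-2$. The $E_j$ are disjoint and each meets $S$ once. So $B$ is simply connected, and its intersection form is nondegenerate over $\QQ$. Put
$$E=\textstyle\sum E_j,\qquad R=S+E,\qquad\Sigma=S+R,\qquad T=\Sigma-E_5.$$
We will use these intersection numbers:
\begin{equation}\label{table}
\begin{array}{c|ccccc}
&S&R&E_5&\Sigma&T\\ \hline
\Sigma&1&1&0&2&2\\
T&0&2&2&2&0\\
S+3\Sigma&1&6&1&7&6
\end{array}
\end{equation}
Note that $[F]=\frac12\Sigma$ on $B$.

\begin{lem}\label{lagr}
The classes $S,R,E_5$ are represented by Lagrangian spheres in $(B,\omega_B)$, the class $T$ by a Lagrangian torus, and $n\Sigma$ by a connected Lagrangian surface of genus $n^2+1$ for each $n\geq1$.
\end{lem}

\begin{proof}
Holomorphic curves are Lagrangian for $\omega_B$. This covers $S$ and the $E_j$. Applying the Dehn twists in $E_1,\dots,E_5$ to $S$ gives $R$.

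Squaring covectors maps $T^*\mathcal O$ to the line bundle of quadratic differentials with simple poles at the five cone points. This bundle has degree 1, so its total space is $\CP^2$ minus a point. The map is a double cover branched along the zero section and five fibers, and lines pull back to the class $\Sigma$. The preimage of a general curve of degree $n$ is smooth and connected, and has genus $n^2+1$ by adjunction. A general line through the fifth node of the branch curve gives a torus in the class $T$. Fiberwise scaling moves these curves into $B$.
\end{proof}

Call the classes $\pm S,\pm R,\pm E_5,\pm n\Sigma,\pm nT$ ($n\geq1$) \emph{allowed}, and assign them the genera $0,0,0,n^2+1,1$ respectively. An \emph{admissible path} is a continuous piecewise linear map $\beta:[-24,24]\to H^2(B;\RR)$ such that
\begin{itemize}
\item $\beta(\pm24)=\pm12\Sigma$, and the slope is $R$ near both ends;
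\item at each corner $t_i$ the slope drops by an allowed class $A_i$ with $\beta(t_i)\cdot A_i>0$.
\end{itemize}
Its \emph{total genus} is the sum of the genera of the $A_i$.

\begin{lem}\label{paths}
There is a constant $c'$ such that, for all integers $r,h\geq c'$ and every prime $p$, there is an admissible path with $r$ corners and total genus $h$ in which four consecutive classes are $\Sigma,pT,\Sigma,pT$.
\end{lem}

\begin{proof}
Consider first \emph{half paths}. These are defined on $[0,24]$, satisfy the same conditions at $24$ and at the corners, and have $\beta(0)=0$. Such a path is given by
$$\beta(t)=12\Sigma+(t-24)R-\sum_{t_i>t}(t_i-t)A_i,$$
and $\beta(0)=0$ means
\begin{equation}\label{moment}
\textstyle\sum t_iA_i=-12E.
\end{equation}
Here is one:
$$\begin{array}{c|cccc}
t_i&1&2&10&23\\ \hline
A_i&S&4\Sigma&-2\Sigma&S\\
\beta(t_i)&S+3\Sigma&S+6\Sigma&S-2\Sigma&S+11\Sigma\\
\beta(t_i)\cdot A_i&1&52&6&9
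\end{array}$$
Replace its second corner by five corners: $2\Sigma$ at $2$, $T$ at $2\pm\eta$, and $E_5$ at $2\pm2\eta$, with $\eta$ small. This preserves \eqref{moment}. It preserves the inequalities because $S+6\Sigma$ is positive on $\Sigma$, $T$ and $E_5$. We now have a half path with 8 corners, total genus 12 and initial slope $S+3\Sigma$. Every allowed class lies in the real span of its classes.

Take any ordered list of classes among $S,R,E_5,n\Sigma,nT$ whose sum $A$ is a nonnegative combination of $\Sigma$ and $T$. Insert them as new corners at distinct times in $[\delta,\delta+\delta^2]$. By the spanning property, we can restore \eqref{moment} by moving the eight old corners by $O(\delta)$. For small $\delta$ their inequalities persist. At the new corners
$$\beta=\delta(S+3\Sigma+A)+O(\delta^2),$$
so their inequalities hold by \eqref{table}. The result is a half path with initial slope $S+3\Sigma+A$. Two lists with the same sum give half paths $\beta_+$ and $\beta_-$ with the same initial slope. Then $\beta_+(t)$ for $t\geq0$ and $-\beta_-(-t)$ for $t\leq0$ form an admissible path, with no corner at $0$.

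For $\beta_-$ use the list
$$\Sigma,\ pT,\ \Sigma,\ pT,\ d_1\Sigma,\dots,d_5\Sigma,$$
followed by $k\geq4$ pairs $(S,R)$. For $\beta_+$ use the same list, but replace $j\in\{0,1,2,3\}$ of the pairs by the single class $\Sigma$, and $j'\in\{0,1\}$ further pairs by $(T,E_5)$. The two sums agree, and the path has
$$r=34+4k-j,\qquad h=46+2\textstyle\sum d_i^2+2j+j'.$$
Every sufficiently large integer is a sum of five positive squares, so all large $r$ and $h$ occur.
\end{proof}

Let $q:P\to T^*\mathcal O$ be the pullback of the Seifert bundle $L$. Splitting covectors by means of $\alpha$ identifies $T^*L$, for any $\epsilon>0$, with
\begin{equation}\label{cotangent}
\big(P\times\RR,\ q^*\omega_B+\epsilon\,d(t\alpha)\big).
\end{equation}
Let $V_0$ be the part with $|t|\leq25$ over the chosen disk bundle. It is a tubular neighborhood of $L$, with boundary $L\times S^2$.

\begin{prop}\label{filling}
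An admissible path gives, for small $\epsilon$, a compact symplectic manifold $V$ that agrees with $V_0$ near its boundary. It contains a neck $Y$ over $B$ whose surfaces represent the $A_i$ and have the assigned genera. Up to homotopy, $V$ is obtained from $Y$ by attaching ten $4$-cells.
\end{prop}

\begin{proof}
We first pass from $T^*\mathcal O$ to $B$ at the levels $t=\pm24$, by inserting isolated fixed points.

Let $\CC^*$ act on $\CC^3$, with coordinates $(x,y,z)$, by the weights $(-1,-1,2)$. Let $\lambda_0$ be the standard primitive of the flat K\"ahler form, scaled so that
$$\mu:=\lambda_0(\xi)=2|z|^2-|x|^2-|y|^2.$$
Use $q=\pm\sqrt z\,(x,y)$ to map $\CC^3$ to a holomorphic Darboux chart $\CC^2/\pm1$ at the $j$th singular point, and let $O_j$ be a small ball around that point on which $F=0$. The form $q^*d\theta$ is half the contraction of $dx\wedge dy\wedge dz$ with the holomorphic generator of the action. So it is holomorphic on $\CC^3$. Away from the origin its real part has rank 4, with kernel tangent to the $\CC^*$-orbits.

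In this chart $P=(\CC^2\times S^1)/\pm1$. The map
$$(x,y,z)\mapsto\big(\pm(\sqrt z\,x,\sqrt z\,y,\sqrt z/|\sqrt z|),\ t=24+\mu\big)$$
identifies $\{z\neq0\}$ equivariantly with the complement in $P\times\RR$ of the half cylinder $t\leq24$ over the singular point. Use it to replace $P|_{O_j}\times\RR$ by $q^{-1}(O_j)\subset\CC^3$, for each $j$. The levels above 24 are unchanged. The levels below 24 become copies of a circle bundle $P'\to B$, given locally by $\{(x,y)\neq0\}/\RR_+$. This bundle agrees with $P$ off the $E_j$, and over $E_j$ it is the Hopf bundle with the reversed action. So $c(P')\cdot E_j=-1$, and
$$c(P')=\tfrac12\Sigma+\tfrac12E=R.$$
Choose a connection $\alpha'$ on $P'$ equal to $\alpha$ outside a compact part of the preimage of $\bigcup O_j$.

Fix a small $\eta$. By a partition of unity there is an invariant 1-form $\lambda$ with $\lambda(\xi)=t-24$ that equals
\begin{itemize}
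\item $\lambda_0$ near the five origins;
\item $(t-24)\alpha$ for $t\geq24+\eta$, and over the complement of $\bigcup O_j$;
\item $(t-24)\alpha'$ for $t\leq24-\eta$.
\end{itemize}
Put $\Theta=d\lambda+24\,q^*F$. We claim that $q^*\omega_B+\epsilon\Theta$ is symplectic on $\{24-2\eta\leq t\leq25\}$ for small $\epsilon$. On a fixed neighborhood of the origins it is a K\"ahler form plus the real part of a $(2,0)$-form, so it tames the complex structure for every $\epsilon>0$. On the remaining compact set, $\Theta$ is nonzero on the kernel of $q^*\omega_B$, because $\iota_\xi\Theta=-dt$. There the cube of the form is $3\epsilon\,q^*\omega_B^2\wedge\Theta+O(\epsilon^2)$, and the leading term vanishes nowhere. This proves the claim.

Do the same at the level $-24$, using $t=-24-\mu$, the primitive $-\lambda_0$, and $\Theta=d\lambda-24\,q^*F$. Near the origins this form tames the conjugate complex structure. Both pieces agree with \eqref{cotangent} for $|t|\geq24+\eta$ and over the collar of $\partial B$. On their inner sides they have the form \eqref{free}, with moment map $\epsilon t$ and with forms $\omega_B+\epsilon\sigma_t$ on $B$, where
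\begin{equation}\label{ends}
\sigma_t=(t\mp24)\,d\alpha'\pm24F,\qquad[\sigma_t]=\beta(t).
\end{equation}

Next we join the two pieces. Put $P_0=P'$. Obtain $P_i$ from $P_{i-1}$ by tensoring with a line bundle, trivialized on the collar, whose relative Chern class is $A_i\in H_2(B)=H^2(B,\partial B)$. Since $\sum A_i=0$, we have $P_r\cong P'$ relative to the collar. Choose connections on the $P_i$ equal to $\alpha$ on the collar, taking $\alpha'$ on $P_0$ and $P_r$. Integrating their curvatures in $t$ extends the lower family \eqref{ends} to closed forms $\sigma_t$ in the classes $\beta(t)$, equal to $tF$ on the collar.

We are free to replace $(\sigma_t,\alpha_t)$ by $(\sigma_t+d\gamma_t,\alpha_t+\dot\gamma_t)$, for 1-forms $\gamma_t$ that vanish near $\partial B$. Since $H^2(B,\partial B;\RR)\to H^2(B;\RR)$ is injective, this lets us match the upper family \eqref{ends}. Let $K_i$ be the oriented Lagrangian of Lemma \ref{lagr} in the class $A_i$, or in the class $\pm T$ if $A_i=\pm nT$. Since $\int_{K_i}\sigma_{t_i}>0$, the same freedom lets us make $\sigma_{t_i}|_{K_i}$ a positive area form, as in \cite[Lemma 1.6]{Gom}.

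For small $\epsilon$, all the forms $\omega_B+\epsilon\sigma_t$ are symplectic, and $K_i$ is symplectic at the level $t_i$. Take $C_i=K_i$ unless $A_i=\pm nT$ with $n>1$. In that case take for $C_i$ a braided torus, as in \cite{FS}: the image of
$$(\phi,\psi)\mapsto(n\phi,\psi,\delta e^{2\pi\sqrt{-1}\,\phi})\in K_i\times D^2.$$
It is embedded and represents $A_i$, and it is symplectic for small $\delta$. Lemma \ref{neck} now gives a neck $Y$ that fits between the two pieces. Let $V$ be the union. Outside $Y$, the function $|t|$ has exactly ten critical points, each of index 4.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Take a path from Lemma \ref{paths} and the corresponding $V$. Multiply the symplectic forms on $V$ and $V_0$ by a small constant. By fiberwise dilation and Weinstein's theorem, $V_0$ then embeds in $X$ as a neighborhood of $L$. Let $X^\circ$ be the complement of its interior, and put $X'=X^\circ\cup V$.

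By Propositions \ref{topology} and \ref{filling}, $V$ is simply connected and
$$c_1(V)=0,\qquad b_2(V)=r+5,\qquad\chi(V)=10+2r-2h.$$
Since $L$ has codimension 3 and $\pi_1(L)\to\pi_1(X)$ is trivial, van Kampen's theorem gives $\pi_1(X')\cong\pi_1(X)$. Since $H^1(L\times S^2;\ZZ)=0$, the group $H^2(X';\ZZ)$ injects into $H^2(X^\circ;\ZZ)\oplus H^2(V;\ZZ)$. Hence $c_1(X')=0$.

\smallskip
\emph{Betti numbers.} The restriction $H^2(V;\QQ)\to H^2(\partial V;\QQ)\cong\QQ$ is onto. To see this, take a wall with $A_i=S$, and consider the fiber sphere of $\partial V$ over a general point of $L$. Its top and bottom faces project to a cotangent disk of $\mathcal O$, which meets $S$ once, and its side lies over $\partial B$. By Proposition \ref{topology}(b), $n_i\in H^2(Y)=H^2(V)$ has degree $\pm1$ on this sphere. Mayer--Vietoris now gives
$$b_2(X')=b_2(X^\circ)+r+4,\qquad\chi(X')=\chi(X)+10+2r-2h.$$
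So $b_2(X')-r$ and $b_3(X')-2h$ depend only on $(X,L)$, and the second is even. All large $b$ and $g$ therefore occur, for every $p$.

\smallskip
\emph{An element of finite order in $Q(X')$.} Let $\tau_1<\tau_2<\tau_3<\tau_4$ be the consecutive walls with classes $\Sigma,pT,\Sigma,pT$. We may use the same surface $C$ at $\tau_1$ and $\tau_3$, and the same braided torus $C'$ at $\tau_2$ and $\tau_4$, with $C$ transverse to $C'$. Let $D$ and $D'$ be the closures of
$$q^{-1}(C)\cap\{\tau_1<t<\tau_3\}\quad\text{and}\quad q^{-1}(C')\cap\{\tau_2<t<\tau_4\}.$$
By \eqref{conic}, these are closed oriented 4-dimensional submanifolds. They meet transversally in one 2-sphere for each point $a\in C\cap C'$, namely the closure of $q^{-1}(a)\cap\{\tau_2<t<\tau_3\}$.

Oriented by $dt\wedge\alpha_t$, these spheres are all homologous. Indeed, join two of the points by an arc in $C'\times\{\tau_2\}$ and by an arc in $C\times\{\tau_3\}$. The resulting loop in $B\times[\tau_2,\tau_3]$ bounds a disk, and the circle orbits over this disk sweep out a homology between the two spheres. Let $y\in H^4(X';\ZZ)$ be dual to one of the spheres. Then
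$$[D]\cup[D']=\pm(C\cdot C')\,y=\pm2p\,y,$$
so $y$ has finite order in $Q(X')$.

\smallskip
\emph{Its order is divisible by $p$.} Let $\nu\cong T^2\times D^2$ be the tubular neighborhood in which $C'$ is braided. Let $Y'$ be the part of the wall piece \eqref{conic} at $\tau_2$ that lies over $\nu$, and let $Y'_-$ be its lowest level. Use coefficients in $\FF_p$. By Proposition \ref{topology}(c), every class in $H^2(X')$ restricts on $Y'$ to a class pulled back from $\nu$. So all products of two such classes vanish on $Y'$.

On the other hand, $Y'$ is obtained from $Y'_-$ by attaching the disk bundle $\{u=0\}$ over $C'$. This gives an exact sequence
$$H^3(Y'_-)\to H^4(Y',Y'_-)\cong\FF_p\to H^4(Y').$$
The first map is evaluation on the circle bundle over $C'$. It is zero, because that bundle maps with degree $p$ to the circle bundle over $T^2$, onto which $Y'_-$ retracts. The sphere dual to $y$ misses $Y'_-$ and meets $\{u=0\}$ transversally in one point. So $y|_{Y'}$ is the image of a generator of $\FF_p$, and it is nonzero. Thus $y$ is nonzero in $Q(X')\otimes\FF_p$, and its order in $Q(X')$ is divisible by $p$.
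\end{proof}

\section{Concluding remarks}

Theorem \ref{main1} settles which Betti numbers occur in the simply connected case. Theorem \ref{main2} does not settle this for general $G$, and we have not tried to make $c(G)$ small. Some dependence on $G$ is unavoidable, since $H_2(X)\to H_2(G)$ is onto.

We do not prescribe the cubic form on $H^2$ or the Pontryagin class. In particular, we do not know whether the smooth manifold $\CP^3$ carries a symplectic form with $c_1=0$. We also do not decide which manifolds of Theorem \ref{main1} with $b_3>0$ are K\"ahler. If simply connected K\"ahler Calabi--Yau threefolds have only finitely many topological types, then all but finitely many of our examples admit no K\"ahler structure with $c_1=0$.

The surgery of Section \ref{group} is local. It shows that the unit cotangent bundle of $L$ has simply connected strong symplectic fillings with $c_1=0$ and every even Euler characteristic. It would be interesting to know which other 3-manifolds share this property.

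\end{document}
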